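\documentclass[11pt,reqno]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\UW}{\operatorname{UW}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Collapsing under bounded Ricci curvature]{Collapsing under bounded Ricci curvature: F-structures away from codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

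\begin{abstract}
We prove that a sufficiently collapsed $n$-manifold with bounded Ricci curvature carries an F-structure of positive rank outside a closed set of small Urysohn $(n-3)$-width. Nothing is assumed on local covers, on the topology, or on integrals of the curvature. The underlying thick-thin decomposition fails with $n-4$ in place of $n-3$. As an application we obtain, in every dimension $n\ge4$, a topological obstruction to collapsing that depends on the upper Ricci bound: if $N$ is a closed hyperbolic $(n-2)$-manifold, then every metric on $\R P^2\times N$ with $|\Ric|\le n-1$ has volume at least $c(n)\Vol(N)$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The collapsing theory of Cheeger, Fukaya and Gromov \cite{CG1,CG2,CFG} shows that small volume and bounded sectional curvature force symmetry. If all unit balls of a complete $n$-manifold with $|\sec|\le1$ have small volume, then it carries an F-structure of positive rank, i.e., a compatible system of local torus actions without fixed points. A basic problem is to find what remains of this theory under the bound
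\begin{equation}\label{ric}
|\Ric_M|\le n-1 .
\end{equation}
The statement itself becomes false. Anderson \cite{An92} constructed $4$-manifolds that satisfy \eqref{ric} and collapse to $T^3$, while small non-flat regions appear near every point and the Euler characteristic tends to infinity.

The known structure theorems control such regions by an additional hypothesis. One hypothesis is bounded local covering geometry: the universal covers of balls of a fixed size are non-collapsed, or almost Euclidean. In this setting Jiang-Kong-Xu \cite{JKX} proved $C^{1,\alpha}$-regularity of regular limit spaces and an optimal fibration theorem; see also \cite{DWY,NZ,HKRX,Rong,Wang}. Another is a bound on $\int|\operatorname{Rm}|^2$, under which Cheeger-Tian \cite{CT} showed that Einstein $4$-manifolds collapse with locally bounded curvature away from finitely many points. Without collapsing, Cheeger-Naber \cite{CN} needed no further hypothesis to show that the geometry is bounded away from a set of codimension four.

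In this paper we prove a structure theorem that assumes only \eqref{ric}. Instead of requiring bounded covering geometry at a fixed scale, we let the scale depend on the point.

Let $(M,g)$ be a complete Riemannian $n$-manifold; throughout, $n\ge 4$. An \emph{immersed chart of radius $r$} at $x$ is a $C^2$ local diffeomorphism $\psi:B^n_r(0)\to M$ with $\psi(0)=x$, such that the matrix $(g_{ij})$ of $\psi^*g$ satisfies
\[
\|g_{ij}-\delta_{ij}\|_{C^0}+r\|\partial_k g_{ij}\|_{C^0}\le10^{-3}
\]
in Euclidean tensor norms (cf.\ the weak norms of \cite{PWY}). The \emph{covering regularity scale} $\rho(x)$ is the supremum of the radii $r\le1$ of such charts. We call $x$ \emph{$\epsilon$-thick} if
\[
\Vol(B_{\rho(x)}(x))\ge\epsilon\rho(x)^n,
\]
and \emph{$\epsilon$-thin} otherwise. The classical theory applies at thin points after rescaling, and at points where $\rho$ is bounded below. It does not describe the closed set
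\[
\mathcal S(\epsilon,s)=\{x\in M:\ x\text{ is $\epsilon$-thick and }\rho(x)\le s\}.
\]
In Anderson's examples this set becomes dense. We show that it is nevertheless of low dimension in the following sense. The \emph{Urysohn $k$-width} $\UW_k(A)$ of $A\subset M$ is the infimum of those $d$ for which $A$ has a locally finite closed cover of multiplicity $\le k+1$ by sets of diameter $\le d$ in $M$.

\begin{theorem}[thick-thin decomposition]\label{thm-width}
For any $\epsilon>0$ there are $\sigma(n,\epsilon)>0$ and $C(n,\epsilon)>0$ such that every complete $n$-manifold with $|\Ric|\le n-1$ satisfies
\[
\UW_{n-3}(\mathcal S(\epsilon,s))\le C(n,\epsilon)\,s\qquad\text{for all }0<s\le\sigma(n,\epsilon).
\]
\end{theorem}

\begin{theorem}[F-structure away from codimension three]\label{thm-F}
There are $v(n)>0$ and $C(n)>0$ such that the following holds. Let $M$ be a complete $n$-manifold with $|\Ric_M|\le n-1$, all of whose unit balls have volume $\le v\le v(n)$. Then there is a closed set $Z\subset M$ such that
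\begin{enumerate}[(\ref{thm-F}.1)]
\item $M\setminus Z$ carries an F-structure of positive rank;
\item $\UW_{n-3}(Z)\le C(n)v^{1/n}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The number $n-3$ in Theorem \ref{thm-width} is optimal. For a fixed $\epsilon$ and every $s$, there is a complete Ricci-flat $n$-manifold with $\UW_{n-4}(\mathcal S(\epsilon,s))=\infty$; see Proposition \ref{prop-sharp}. Thus collapsing costs exactly one dimension compared with \cite{CN}.

For comparison, a manifold as in Theorem \ref{thm-F} satisfies $\UW_{n-1}(M)\le C(n)v^{1/n}$ by Gromov \cite{Gr82} and Guth \cite{Guth}, but $\UW_{n-2}(M)$ need not be small. If $\UW_{n-3}(M)$ is already small, then $Z$ may be all of $M$. This happens for the product of a tiny Ricci-flat K3 surface with a flat torus.
\end{remark}

We now give an application. In dimension four the Chern-Gauss-Bonnet formula gives $\chi(M)\ge-C\Vol(M)$ under \eqref{ric}, and this inequality uses the upper Ricci bound. The classical lower bounds for the volume in higher dimensions, by simplicial volume or volume entropy \cite{Gr82}, use only the lower Ricci bound. To our knowledge it was not known whether, for $n\ge5$, the upper bound places any further restriction on which manifolds can collapse.

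Let $f:M^n\to N^{n-2}$ be a smooth map between closed connected manifolds. The \emph{fiber class} of $f$ is the bordism class of the surface $f^{-1}(y)\to M$, where $y$ is a regular value. We use oriented bordism if $M$ and $N$ are oriented, and unoriented bordism otherwise. The fiber class is a homotopy invariant of $f$. We call it \emph{toral} if it is represented by a map from a possibly empty union of tori and Klein bottles. A fiber of odd Euler characteristic gives a class that is not toral.

\begin{theorem}[volume inequality]\label{thm-vol}
There is $c(n)>0$ such that the following holds. Let $M$ be a closed $n$-manifold with $|\Ric_M|\le n-1$, and let $N$ be a closed hyperbolic $(n-2)$-manifold. If there is a map $M\to N$ whose fiber class is not toral, then
\[
\Vol(M)\ge c(n)\Vol(N).
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $N$ be a closed hyperbolic $(n-2)$-manifold.
\begin{enumerate}[(\ref{cor}.1)]
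\item Every metric on $\R P^2\times N$ with $|\Ric|\le n-1$ has volume $\ge c(n)\Vol(N)$.
\item If $N$ is orientable, the same bound holds on a closed orientable $n$-manifold with zero simplicial volume and fundamental group $K\times\pi_1(N)$. Here $K$ is a finite group independent of $N$.
\item Every metric on $\R P^2\times T^{n-2}$ satisfies $\sup|\Ric|\cdot\diam^2\ge c'(n)>0$.
\end{enumerate}
\end{corollary}

Shrinking the first factor collapses $\R P^2\times N$ with $\sec\ge-1$ and bounded diameter. So the upper Ricci bound is essential in Theorem \ref{thm-vol}. Likewise $\R P^2\times T^{n-2}$ has $\sec\ge0$, although it is not almost Ricci-flat.

All these results come from an estimate of Sard type, which needs only a lower Ricci bound. Call $B_r(x)$ an \emph{$\eta$-bubble} if $\Vol(B_r(x))\ge\eta r^n$ and there is no $\eta$-splitting map $B_r(x)\to\R^{n-3}$ (Definition \ref{def-split}). We write $|\cdot|$ for outer Lebesgue measure and $\conv$ for the convex hull.

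\begin{theorem}\label{thm-sard}
For any $\eta>0$ there are $r_0(n,\eta)>0$ and $C(n,\eta)>0$ such that the following holds. Let $M^n$ be complete with $\Ric\ge-(n-1)$. Let $\mathcal B$ be any family of $\eta$-bubbles with centers in $B_1(p)$ and radii $\le r_0$. If $u:B_4(p)\to\R^{n-2}$ is smooth, $|\nabla u|\le1$ and $|\Delta u|\le1$, then
\[
\Big|\bigcup_{B\in\mathcal B}\conv u(B)\Big|\le C(n,\eta)\Vol(B_1(p)).
\]
\end{theorem}

The idea of measuring the image of the bad balls under a map to $\R^{n-2}$ is taken from the slicing theorem of \cite{CN}. That theorem is about splitting maps, whereas here $u$ is arbitrary. This matters, because a collapsed manifold need not have splitting maps near the points we must control. The new observation is a count. On a bubble of radius $r$, at least \emph{two} of the $n-2$ components of $u$ have gradient no larger than about $r(|\nabla^2u|+1)$. So the image of the bubble has measure at most about $r^n(|\nabla^2u|+1)^2$. The sum of these terms is exactly what Bochner's formula controls.

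The codimension four theorem shows that every point of $\mathcal S(\epsilon,s)$ is the center of a bubble. We then cut $M$ along randomly chosen level sets of cutoff functions. By Theorem \ref{thm-sard} the levels can be chosen so that no $n-2$ of these hypersurfaces meet in $\mathcal S(\epsilon,s)$, which gives Theorem \ref{thm-width}.

The paper is organized as follows. Section 1 states the known results that we use. Theorem \ref{thm-sard} is proved in Section 2, and Theorem \ref{thm-width} and its sharpness in Section 3. Section 4 treats the thin part and proves Theorem \ref{thm-F}. Section 5 contains the proofs of Theorem \ref{thm-vol} and Corollary \ref{cor}.

\section{Preliminaries}

Manifolds are complete. Unless more is indicated, $c$ and $C$ denote positive constants that depend only on $n$.

\subsection{Analysis under a lower Ricci bound}
Let $\Ric\ge-(n-1)$ and $r\le100$. We use Bishop-Gromov volume comparison freely. It implies that the Hardy-Littlewood maximal operator over radii $\le1$ is bounded on $L^2$. None of the following facts needs a lower volume bound.

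The Poincar\'e inequality \cite{Buser} holds on $B=B_r(x)$:
\begin{equation}\label{poincare}
\fint_B|f-f_B|^q\le Cr^q\fint_B|\nabla f|^q,\qquad q=1,2,\quad f_B=\fint_Bf.
\end{equation}
If $f\ge0$ is locally Lipschitz and $\Delta f\ge-(n-1)f-A$ weakly on $B_{2r}(x)$, with $A\ge0$ constant, then Moser iteration (see \cite{SC}) gives
\begin{equation}\label{mean}
\sup_{B_r(x)}f\le C\Big(\fint_{B_{2r}(x)}f+Ar^2\Big).
\end{equation}
By \cite{CC96} there is a smooth \emph{cutoff function} $0\le\varphi\le1$, equal to $1$ on $B_r(x)$ and supported in $B_{2r}(x)$, with $r|\nabla\varphi|+r^2|\Delta\varphi|\le C$. Integrating Bochner's formula against $\varphi$ gives, for any constant $a$,
\begin{multline}\label{bochner}
\int\varphi|\nabla^2w|^2\le\int\Big(\tfrac12|\Delta\varphi|\,\big||\nabla w|^2-a\big|+\varphi(\Delta w)^2\\
+|\nabla\varphi||\nabla w||\Delta w|-\varphi\Ric(\nabla w,\nabla w)\Big).
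\end{multline}

\subsection{Splitting maps and the codimension four theorem}

\begin{definition}[{\cite[Definition 1.20]{CN}}]\label{def-split}
A harmonic map $h=(h_1,\dots,h_k):B_r(x)\to\R^k$ is an \emph{$\eta$-splitting map} if $dh$ has operator norm $\le1+\eta$ and, for all $a,b$,
\[
\fint_{B_r(x)}|\langle\nabla h_a,\nabla h_b\rangle-\delta_{ab}|^2<\eta^2,\qquad r^2\fint_{B_r(x)}|\nabla^2h_a|^2<\eta^2 .
\]
\end{definition}

\begin{theorem}[{\cite{CC96}, see \cite[Lemma 1.21]{CN}}]\label{thm-CC}
There is $L=L(n)\ge1$ such that the following holds. Let $(M_i^n,x_i)\to(X,x)$ in the pointed Gromov-Hausdorff topology, with $\Ric_{M_i}\ge-\eta_i\to0$. If each $B_L(x_i)$ admits an $\eta_i$-splitting map to $\R^k$, then $B_{10}(x)$ is isometric to a ball in a product $\R^k\times Y$.
\end{theorem}

\begin{theorem}[{\cite[Theorems 1.4, 1.8 and Remark 1.11]{CN}}]\label{thm-CN}
Consider pointed $n$-manifolds $(M,p)$ with $|\Ric|\le n-1$ and $\Vol(B_1(p))\ge v>0$.
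\begin{enumerate}[(\ref{thm-CN}.1)]
\item The singular set of any of their limit spaces has Hausdorff dimension $\le n-4$.
\item Let $r_h$ be the harmonic radius. For $r\le1$, the $r$-neighborhood of $\{x\in B_1(p):r_h(x)\le r\}$ has volume $\le C(n,v)r^3$.
\end{enumerate}
\end{theorem}

The regular set of such a limit is open, and the convergence is $C^{1,\alpha}$ there. If $|\Ric|\to0$, the limit metric on it is smooth and Ricci-flat \cite{An90,CC97}.

\subsection{F-structures and smoothing}\label{sub-F}
An F-structure \cite{CG1} is a sheaf of tori with a local action which, near each orbit, comes from a torus action on a finite cover. Its orbits are compact and connected. It has \emph{positive rank} if all orbits have positive dimension, and it is \emph{pure} if the sheaf is locally constant.

We use the regular atlases of \cite[\S1]{CG1}. Given an F-structure of positive rank, any compact subset of its domain is covered by open sets $U_1,\dots,U_l$ with the following properties. Each $U_\alpha$ carries a pure substructure $\mathcal F_\alpha$ of positive rank, whose orbits are compact subsets of $U_\alpha$, and
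\begin{equation}\label{nested}
\mathcal F_\alpha\subset\mathcal F_\beta\quad\text{on }U_\alpha\cap U_\beta\quad\text{whenever }\alpha<\beta .
\end{equation}

\begin{theorem}[{\cite[Theorem 0.1]{CG2}}]\label{thm-CG}
Let $M^n$ be complete with $|\sec|\le1$, and let $0<\iota\le\iota(n)$. Then some open set containing all points of injectivity radius $\le\iota$ carries an F-structure of positive rank, whose orbits have diameter $\le C\iota$.
\end{theorem}

\begin{theorem}[{\cite[Theorems 1.1 and 1.4]{PWY}}]\label{thm-PWY}
Let $(M^n,g)$ be complete, with an immersed chart of radius $r$ at every point. Then there is a metric $g'$ with $\frac12g\le g'\le2g$ and $|\sec_{g'}|\le C(n,r)$. If moreover $\diam(M)\le c(n,r)$, then $M$ is an infra-nilmanifold.
\end{theorem}

The hypothesis in \cite{PWY} is a $C^{0,\alpha}$-bound in harmonic immersed charts. Our $C^1$-bound implies it: solve the Dirichlet problem for the coordinate functions on small balls of the chart and apply the $W^{2,p}$-estimate.

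\section{The image of bubbles under maps with bounded Laplacian}

We first show that if a map is almost affine in every direction, relative to its own size in that direction, then it yields a splitting map. For $u$ with values in $\R^k$ and $e\in\R^k$, put $u_e=\langle u,e\rangle$.

\begin{lemma}\label{lem-affine}
For any $\eta>0$ there is $\tau=\tau(n,\eta)>0$ such that the following holds. Let $\Ric\ge-(n-1)\tau$ and $B=B_{16}(x)$. Let $u:\overline B\to\R^k$, $k\le n$, be smooth, and suppose that
\begin{equation}\label{affine}
\fint_B|\nabla^2u_e|+\sup_B|\Delta u_e|<\tau\fint_B|\nabla u_e|\qquad\text{for all }e\ne0 .
\end{equation}
Then there is an $\eta$-splitting map $B_1(x)\to\R^k$.
\end{lemma}

\begin{proof}
Balls without a center are centered at $x$. Let $w=u_e$, with $e$ scaled so that $\fint_B|\nabla w|=1$. By \eqref{poincare} applied to $|\nabla w|$,
\begin{equation}\label{gradw}
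\fint_B\big||\nabla w|-1\big|\le C\tau .
\end{equation}

There is a point $y$ with $d(x,y)=8$. Otherwise $M=B$ is closed, and
\[
1\le\fint_M|\nabla w|^2=-\fint_M(w-w_M)\Delta w\le C\tau,
\]
which is false for small $\tau$. A function $f\in W^{1,2}_0(B_4)$ vanishes on $B_4(y)$, which has a definite proportion of the volume of $B$. Hence \eqref{poincare} gives $\int f^2\le C\int|\nabla f|^2$.

Let $h=h_e$ be the harmonic function on $B_4$ with $w-h\in W^{1,2}_0(B_4)$. Then
\[
\fint_{B_4}|\nabla(w-h)|^2=-\fint_{B_4}(w-h)\Delta w\le C\tau\Big(\fint_{B_4}|\nabla(w-h)|^2\Big)^{1/2}.
\]
Together with \eqref{gradw}, this gives $\fint_{B_4}||\nabla h|-1|\le C\tau$. By Bochner's formula, $f=(|\nabla h|-1)_+$ satisfies $\Delta f\ge-(n-1)\tau(f+1)$. We apply \eqref{mean} to $f$, and then \eqref{bochner} to $h$ with $a=1$. This gives
\begin{equation}\label{hest}
\sup_{B_2}|\nabla h|\le1+C\tau,\qquad\fint_{B_2}\big||\nabla h|^2-1\big|\le C\tau,\qquad\fint_{B_1}|\nabla^2h|^2\le C\tau .
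\end{equation}

The map $e\mapsto h_e$ is linear, so $Q(e)=\fint_{B_1}|\nabla h_e|^2$ is a quadratic form. By \eqref{hest}, $|Q(e)-1|\le C\tau$ whenever $e$ is scaled as above. So $Q$ is positive definite, and \eqref{hest} holds, with a larger $C$, for all $e$ with $Q(e)=1$. Let $e_1,\dots,e_k$ be a $Q$-orthonormal basis. Applying \eqref{hest} to all $Q$-unit vectors, in particular to $e_a$ and $(e_a\pm e_b)/\sqrt2$, we see that $(h_{e_1},\dots,h_{e_k})$ is a $C\sqrt\tau$-splitting map on $B_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sard}]
In this proof $C$ may depend on $\eta$. Let $\tau$ be as in Lemma \ref{lem-affine}, and let $r_0=\min\{\sqrt\tau,10^{-2}\}$.

{\bf Step 1.} We estimate the image of one bubble $B_r(x)\in\mathcal B$. Put
\[
E=1+\fint_{B_{16r}(x)}|\nabla^2u| .
\]
Let $H\subset\R^{n-2}$ be any linear hyperplane, so that $\dim H=n-3$. Apply Lemma \ref{lem-affine} in the metric $r^{-2}g$ to the projection of $u$ to $H$. Since $B_r(x)$ is a bubble, \eqref{affine} must fail. Thus $H$ contains a unit vector $e$ with
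\begin{equation}\label{degenerate}
\fint_{B_{16r}(x)}|\nabla u_e|\le\tau^{-1}rE .
\end{equation}
Choose one such vector $e_1$, and then a second one $e_2$ in $H=e_1^\perp$.

For $e=e_1,e_2$, apply \eqref{mean} to $|u_e-(u_e)_{B_{16r}(x)}|$ with $A=1$. By \eqref{poincare} and \eqref{degenerate}, the oscillation of $u_e$ on $B_{5r}(x)$ is at most $Cr^2E$. In each of the other $n-4$ directions of an orthonormal basis, the oscillation is at most $10r$. Hence $u(B_{5r}(x))$ lies in a rectangular box $P$ with
\begin{equation}\label{box}
|P|\le Cr^{n-4}(r^2E)^2=Cr^nE^2 .
\end{equation}

{\bf Step 2.} We sum over the bubbles. Let $\mathcal M$ be the maximal function, over radii $\le1$, of $|\nabla^2u|\chi_{B_2(p)}$. For $y\in B_r(x)$ we have $B_{16r}(x)\subset B_{17r}(y)\subset B_2(p)$, so $E\le C(1+\mathcal M(y))$. Since $\eta r^n\le\Vol(B_r(x))$, \eqref{box} gives
\[
|P|\le C\int_{B_r(x)}(1+\mathcal M)^2 .
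\]
By Vitali's lemma there are disjoint balls $B_{r_i}(x_i)\in\mathcal B$ such that every $B\in\mathcal B$ is contained in some $B_{5r_i}(x_i)$. Then $\conv u(B)$ lies in the corresponding box $P_i$, and
\[
\sum_i|P_i|\le C\int_{B_2(p)}(1+\mathcal M)^2\le C\int_{B_2(p)}(1+|\nabla^2u|^2).
\]
By \eqref{bochner} with $a=0$, the right side is at most $C\Vol(B_4(p))\le C\Vol(B_1(p))$.
\end{proof}

\section{Urysohn width of the thick part}

From now on $|\Ric|\le n-1$. We start with four properties of $\rho$.
\begin{enumerate}[(a)]
\item It is unchanged by Riemannian coverings, because immersed charts lift.
\item For $\lambda\ge1$, the scale of $\lambda^2g$ is $\min\{1,\lambda\rho\}$.
\item It satisfies $\rho\ge c\min\{1,r_h\}$.
\item It is $2$-Lipschitz. Indeed, given a chart of radius $r$ at $x$, a geodesic of length $d<r/2$ from $x$ to $y$ lifts to a path from $0$ to some $z$ with $|z|\le2d$. The restriction to $B^n_{r-2d}(z)$ is a chart at $y$.
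\end{enumerate}

\subsection{Thick points are centers of bubbles}

\begin{lemma}\label{lem-bubble}
For any $\epsilon>0$ there is $\eta=\eta(n,\epsilon)>0$ such that $B_{L\rho(x)}(x)$ is an $\eta$-bubble for every $x\in\mathcal S(\epsilon,\eta)$.
\end{lemma}

\begin{proof}
The volume condition holds if $\eta\le\epsilon L^{-n}$. Suppose that the lemma fails for some $\eta_i\to0$ and $x_i\in(M_i,g_i)$. Put $\rho_i=\rho(x_i)$. The metrics $\rho_i^{-2}g_i$ satisfy $|\Ric|\to0$ and $\Vol(B_1(x_i))\ge\epsilon$, and $B_L(x_i)$ admits an $\eta_i$-splitting map to $\R^{n-3}$. Pass to a pointed limit $(X,x)$. By Theorem \ref{thm-CC}, $B_{10}(x)$ is a ball in $\R^{n-3}\times Y$.

If $B_5(x)$ contained a singular point, then its small $\R^{n-3}$-translates would also be singular, contrary to (\ref{thm-CN}.1). So $B_5(x)$ is smooth and Ricci-flat. It is locally the product of $\R^{n-3}$ with a Ricci-flat $3$-manifold, and is therefore flat. Thus $\exp_x:B^n_4(0)\to X$ is a local isometry. Composing it with the maps that realize the $C^{1,\alpha}$-convergence, we obtain for large $i$ an immersed chart of $g_i$ at $x_i$ of radius $3\rho_i\le1$. This contradicts the definition of $\rho_i$.
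\end{proof}

\begin{lemma}\label{lem-small}
For any $\epsilon,\theta>0$ there is $\sigma=\sigma(n,\epsilon,\theta)\in(0,10^{-2})$ such that every smooth $u:B_4(p)\to\R^{n-2}$ with $|\nabla u|,|\Delta u|\le1$ satisfies
\[
\Big|\bigcup_{x\in\mathcal S(\epsilon,\sigma)\cap B_1(p)}\conv u(B_{\rho(x)}(x))\Big|<\theta .
\]
\end{lemma}

\begin{proof}
Take $\eta$ from Lemma \ref{lem-bubble}, and let $\sigma\le\min\{\eta,r_0/L\}$. By Theorem \ref{thm-sard}, there is $v=v(n,\epsilon,\theta)>0$ such that the claim holds whenever $\Vol(B_1(p))\le v$.

Suppose that $\Vol(B_1(p))>v$. The points $x$ in question satisfy $r_h(x)\le C\sigma$. By (\ref{thm-CN}.2), a maximal $\sigma$-separated set of them has at most $C(n,v)\sigma^{3-n}$ elements. So the union is contained in that many Euclidean balls of radius $2\sigma$. Its measure is at most $C(n,v)\sigma$, which is less than $\theta$ for small $\sigma$.
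\end{proof}

\subsection{Choice of the level sets}\label{sub-levels}
Let $\{p_1,p_2,\dots\}$ be a maximal $\frac1{20}$-separated subset of $M$. Let $\varphi_j$ be a cutoff function equal to $1$ on $B_{1/10}(p_j)$ and supported in $B_{1/5}(p_j)$. For a set $J$ of indices, put $\varphi_J=(\varphi_j)_{j\in J}$, and define $t_J$ in the same way for a sequence $(t_j)$.

\begin{proposition}\label{prop-levels}
For any $\epsilon>0$ there is $\sigma=\sigma(n,\epsilon)\in(0,10^{-2})$ for which one can choose $t_j\in[\frac13,\frac23]$ so that
\begin{equation}\label{avoid}
t_J\notin\conv\varphi_J(B_{\rho(x)}(x))
\end{equation}
for every $x\in\mathcal S(\epsilon,\sigma)$ and every set $J$ of $n-2$ indices.
\end{proposition}

\begin{proof}
Let $\sigma$ be given by Lemma \ref{lem-small}, with $\theta=\theta(n)$ to be chosen. If \eqref{avoid} fails, then each $\varphi_j$, $j\in J$, is non-zero somewhere on $B_{\rho(x)}(x)$. So $d(x,p_j)<\frac14$ for all $j\in J$. Hence we need only consider those $J$ whose points $p_j$ are pairwise within distance $\frac12$. Each such $J$ meets at most $D(n)$ others.

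Apply Lemma \ref{lem-small} to $u=c\,\varphi_J$ and $p=p_j$, for one $j\in J$. The values of $t_J$ that violate \eqref{avoid} lie in an open set $A_J\subset\R^{n-2}$ with $|A_J|\le C\theta$. Choose the $t_j$ independently and uniformly in $[\frac13,\frac23]$. The event $\{t_J\in A_J\}$ has probability $\le C\theta$, and it is independent of the family of events with $J'\cap J=\emptyset$.

The Lov\'asz local lemma \cite{EL} says that finitely many events of probability $\le\frac1{4D}$, each independent of the family of all but $D$ of the others, can be avoided simultaneously. It applies if $\theta(n)$ is small. Since the sets $A_J$ are open and $\prod_j[\frac13,\frac23]$ is compact, all of the events can be avoided.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-width}]
Take $\sigma$ and $t_j$ from Proposition \ref{prop-levels}, and define
\[
Q_j=\{\varphi_j\ge t_j\}\cap\bigcap_{i<j}\{\varphi_i\le t_i\}.
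\]
These closed sets have diameter $\le1$ and form a locally finite family. They cover $M$, since $x\in Q_j$ for the least $j$ with $\varphi_j(x)\ge t_j$.

Suppose that $x\in Q_{j_1}\cap\dots\cap Q_{j_{n-1}}$, where $j_1<\dots<j_{n-1}$. Then $\varphi_J(x)=t_J$ for $J=\{j_1,\dots,j_{n-2}\}$, so $x\notin\mathcal S(\epsilon,\sigma)$ by \eqref{avoid}. Hence the cover has multiplicity $\le n-2$ on $\mathcal S(\epsilon,\sigma)$, and $\UW_{n-3}(\mathcal S(\epsilon,\sigma))\le1$.

For $s\le\sigma$, apply this to $(\sigma/s)^2g$, which still satisfies \eqref{ric}. By (b) we obtain $\UW_{n-3}(\mathcal S(\epsilon,s))\le s/\sigma$.
\end{proof}

\subsection{Sharpness of the codimension}

\begin{proposition}\label{prop-sharp}
There is $\epsilon(n)>0$ such that for every $s\in(0,1)$ some complete Ricci-flat $n$-manifold has $\UW_{n-4}(\mathcal S(\epsilon(n),s))=\infty$.
\end{proposition}

\begin{proof}
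By \cite{KRWY} there is a complete, non-flat, Ricci-flat $4$-manifold $X$ with a properly discontinuous isometric $\Z$-action. It is a Riemannian form of the periodic solution of Myers and Korotkin-Nicolai. Let $(M,g)=X\times\R^{n-4}$. Choose a $\Z$-equivariant path $\gamma:\R\to X$, and let $A$ be the image of $\gamma\times\operatorname{id}:\R^{n-3}\to M$.

Define $\rho_\infty$ as $\rho$, but without the restriction $r\le1$. A chart of radius $r$ at $x$ gives $|\operatorname{Rm}|(x)\le Cr^{-2}$, by elliptic regularity for $\Ric=0$ in harmonic coordinates. So $\rho_\infty$ is finite at some point, and by the argument for (d) it is finite and continuous everywhere. The group $\Z\times\R^{n-4}$ acts cocompactly on $A$. Hence there are $R,\epsilon>0$ such that $\rho_\infty\le R$ and $\Vol(B_{\rho_\infty})\ge\epsilon\rho_\infty^n$ on $A$. For the metric $(s/R)^2g$ we then have $A\subset\mathcal S(\epsilon,s)$.

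The action is proper. So a cover of $A$ by sets of uniformly bounded diameter pulls back to such a cover of $\R^{n-3}$. By Lebesgue's covering theorem its multiplicity is at least $n-2$.
\end{proof}

\section{The F-structure on the thin part}

We reduce to bounded curvature by a conformal change. Local forms of Theorem \ref{thm-CG} at the curvature scale appear in \cite{CG2,CT}.

\begin{proposition}\label{prop-thin}
There is $\epsilon_0=\epsilon_0(n)>0$ such that the closed set
\[
\mathcal T=\{x\in M:\Vol(B_{\rho(x)}(x))\le\epsilon_0\rho(x)^n\}
\]
has an open neighborhood $U$ with an F-structure of positive rank, whose orbits satisfy $\mathcal O_x\subset B_{\rho(x)/100}(x)$ for all $x\in U$.
\end{proposition}

\begin{proof}
By (d) there is a smooth function $\hat\rho$ with $\rho/2\le\hat\rho\le\rho$ and $|\nabla\hat\rho|\le3$. The metric $\hat g=\hat\rho^{-2}g$ is complete, since $\hat\rho\le1$. Take a chart of $g$ at $x$ of radius $\rho(x)/10$ and dilate it by $\hat\rho(x)^{-1}$. In it the coefficients of $\hat g$ are uniformly positive definite and $C^1$-bounded. After shrinking the chart and making a linear change of coordinates, we obtain an immersed chart of $\hat g$ of radius $c$. Theorem \ref{thm-PWY} and a rescaling give a metric $g'$ with $|\sec_{g'}|\le1$ and $c\hat g\le g'\le C\hat g$.

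On $B_{\rho(x)/100}(x)$ the metrics $g'$ and $\rho(x)^{-2}g$ are uniformly equivalent. So this ball contains the $g'$-ball of radius $c$ about $x$. For $x\in\mathcal T$, the latter has $g'$-volume $\le C\epsilon_0$. Hence the injectivity radius of $g'$ at $x$ is at most $C\epsilon_0^{1/n}$. Theorem \ref{thm-CG} gives an F-structure of positive rank near $\mathcal T$ with orbits of $g'$-diameter $\le C\epsilon_0^{1/n}$. For small $\epsilon_0$ this is less than $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-F}]
Let $Z=M\setminus U$. Every $x\in Z$ is $\epsilon_0$-thick, so $\epsilon_0\rho(x)^n\le\Vol(B_1(x))\le v$. Thus $Z\subset\mathcal S(\epsilon_0,(v/\epsilon_0)^{1/n})$, and Theorem \ref{thm-width} applies.
\end{proof}

For the application we need functions whose level sets are unions of orbits. They are obtained by averaging, as in the construction of invariant metrics in \cite{CG1}.

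\begin{lemma}\label{lem-average}
Let $M$ be closed. There is a linear map $f\mapsto\bar f$ of $C^\infty(M)$, which we apply componentwise to vector-valued functions, such that the following holds for every smooth $\phi:M\to\R^k$.
\begin{enumerate}[(\ref{lem-average}.1)]
\item $\bar\phi(x)\in\conv\phi(B_{\rho(x)/100}(x))$ for all $x\in M$.
\item If a closed embedded surface $\Sigma\subset\mathcal T$ is a union of level sets of $\bar\phi$, then each component of $\Sigma$ is a torus or a Klein bottle.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $\mathcal T$ by an atlas $(U_\alpha,\mathcal F_\alpha)$, $\alpha=1,\dots,l$, as in Section \ref{sub-F}. Choose $\mathcal F_\alpha$-invariant functions $\chi_\alpha\in C^\infty_c(U_\alpha,[0,1])$ such that the interiors $W_\alpha$ of the sets $\{\chi_\alpha=1\}$ still cover $\mathcal T$. Let $f^\alpha$ be the average of $f$ over the orbits of $\mathcal F_\alpha$ with respect to Haar measure. Define
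\[
A_\alpha f=\chi_\alpha f^\alpha+(1-\chi_\alpha)f,\qquad\bar f=A_l\cdots A_1f .
\]
For $x\in U$, $\bar f(x)$ is the integral of $f$ against a probability measure on $\mathcal O_x$. For $x\notin U$, it is $f(x)$. This proves (\ref{lem-average}.1).

The function $A_\alpha\cdots A_1f$ is $\mathcal F_\alpha$-invariant on $W_\alpha$. Let $\beta>\alpha$. By \eqref{nested} and connectedness, an $\mathcal F_\alpha$-orbit that meets $U_\beta$ lies in a single $\mathcal F_\beta$-orbit. So $A_\beta$ preserves this invariance, and $\bar f$ is $\mathcal F_\alpha$-invariant on $W_\alpha$ for every $\alpha$.

In (\ref{lem-average}.2), $\Sigma\cap W_\alpha$ is therefore a union of $\mathcal F_\alpha$-orbits, each of dimension $1$ or $2$. Let $\Sigma_0$ be a component of $\Sigma$. If it contains such an orbit of dimension $2$, then it equals that orbit and is finitely covered by a torus. Otherwise the tangent lines of the orbits agree on overlaps, by \eqref{nested}, and define a line field on $\Sigma_0$. In both cases $\chi(\Sigma_0)=0$.
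\end{proof}

\section{Volume estimate in terms of the fiber class}

Fix $\epsilon_0$ as in Proposition \ref{prop-thin} and $\sigma=\sigma(n,\epsilon_0)$ as in Proposition \ref{prop-levels}. Then $M=\mathcal T\cup\mathcal S\cup\mathcal G$, where $\mathcal S=\mathcal S(\epsilon_0,\sigma)$ and $\mathcal G$ is the set of $\epsilon_0$-thick points with $\rho>\sigma$. We straighten a given map through the nerve of a cover, following Gromov \cite{Gr82}. The cover is chosen so that the image of $\mathcal S$ has measure zero and the fibers inside $\mathcal T$ consist of orbits.

\begin{proposition}\label{prop-final}
Let $M^n$ be closed with $|\Ric|\le n-1$, and let $N^{n-2}$ be a closed hyperbolic or flat manifold. Suppose that the fiber class of $f:M\to N$ is not toral. Then $\rho>\sigma$ at some point of $M$. If $N$ is hyperbolic, then also $\Vol(M)\ge c\Vol(N)$.
\end{proposition}

\begin{proof}
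Write $N=\tilde N/\Gamma$, where $\tilde N\subset\R^{n-1}$ is the hyperboloid or the affine hyperplane $\{x_0=1\}$, and $\Gamma$ acts linearly. Let $\Pi$ be the radial projection from the convex cone $\R_{>0}\cdot\tilde N$ to $\tilde N$, followed by the covering map to $N$.

{\bf Step 1.} We reduce to the case that $f$ lifts to $\tilde N$ on every unit ball. Loops of length $\le3$ in $M$ represent only finitely many conjugacy classes in $\pi_1(M)$. The finitely generated linear group $\Gamma$ is residually finite. So it has a normal subgroup $\Gamma'$ of finite index that contains no non-trivial image of such a class.

Replace $N$ by $\tilde N/\Gamma'$, and $M$ by the pulled back cover; if the latter is disconnected, we work on each component. This changes neither $\Vol(M)/\Vol(N)$ nor the range of $\rho$. The new fiber projects diffeomorphically to the old one, so its class is still not toral. Now $f$ maps every loop of length $\le3$ to a null-homotopic loop, and hence lifts on every unit ball.

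{\bf Step 2.} We construct a partition of unity. Take $p_j,\varphi_j,t_j$ as in Section \ref{sub-levels}, and average the $\varphi_j$ by Lemma \ref{lem-average}. Then $\bar\varphi_j=1$ on $B_{1/20}(p_j)$ and $\bar\varphi_j=0$ outside $B_{1/4}(p_j)$.

By (\ref{lem-average}.1) and \eqref{avoid}, at each $x\in\mathcal S$ at most $n-3$ indices satisfy $\bar\varphi_j(x)=t_j$. Since $\mathcal S$ is compact, there is $\kappa\in(0,\frac13)$ such that at each $x\in\mathcal S$ at most $n-3$ indices satisfy $|\bar\varphi_j(x)-t_j|\le\kappa$. Let $\lambda:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-\kappa]$ and to $1$ on $[\kappa,\infty)$. Put
\[
\lambda_j=\lambda(\bar\varphi_j-t_j),\qquad\psi_j=\lambda_j\prod_{i<j}(1-\lambda_i).
\]
At every point some $\lambda_j$ equals $1$, so $\sum_j\psi_j=1$. If $\psi_j(x)\ne0$, then either $0<\lambda_j(x)<1$, or $j$ is the first index with $\lambda_j(x)=1$. Therefore
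\begin{equation}\label{mult}
\text{at each point of $\mathcal S$, at most $n-2$ of the $\psi_j$ are non-zero.}
\end{equation}

{\bf Step 3.} We straighten $f$. For $x\in M$, let $\tilde f$ be a lift of $f$ on $B_1(x)$, and set
\[
F(x)=\Pi\Big(\sum_j\psi_j(x)\tilde f(p_j)\Big).
\]
This does not depend on the lift, because $\Gamma$ acts linearly. The map $F$ is smooth, and linear interpolation with $\tilde f(x)$ gives a homotopy from $F$ to $f$.

Every fiber of $F$ is a union of level sets of $(\bar\varphi_j)_j$. Indeed, two points of one level set have the same weights $\psi_j$. They lie in a common ball $B_{1/4}(p_j)$, so a single lift of $f$ on $B_1(p_j)$ can be used for both.

By \eqref{mult}, $F(\mathcal S)$ lies in finitely many geodesic simplices of dimension $\le n-3$, so it has measure zero. Suppose that $F(\mathcal G)$ does not have full measure in $N$. By Sard's theorem there is a regular value $y\notin F(\mathcal S)\cup F(\mathcal G)$. Then $F^{-1}(y)\subset\mathcal T$, and by (\ref{lem-average}.2) it is a union of tori and Klein bottles. It represents the fiber class, which is a contradiction. Hence
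\begin{equation}\label{full}
\Vol(F(\mathcal G))=\Vol(N).
\end{equation}
In particular $\mathcal G\ne\emptyset$, which proves the first assertion.

{\bf Step 4.} Let $N$ be hyperbolic. If $\psi_j(x)\ne0$ for some $x\in\mathcal G$, then $\Vol(B_1(x))\ge\epsilon_0\sigma^n$, and so $\Vol(B_{1/40}(p_j))\ge c$. The balls $B_{1/40}(p_j)$ are disjoint. Thus there are at most $C\Vol(M)$ such indices $j$.

For each $j$, the set $F(\{\psi_j\ne0\})$ lies in the projection of the hyperbolic convex hull of the points $\tilde f(p_i)$ with $p_i\in B_{1/2}(p_j)$. There are at most $C$ of these points. By Carath\'eodory's theorem their hull is a union of at most $C$ geodesic simplices. Geodesic simplices in $\mathbb H^{n-2}$ have uniformly bounded volume. Hence $\Vol(F(\mathcal G))\le C\Vol(M)$, and \eqref{full} gives the second assertion.
\end{proof}

Theorem \ref{thm-vol} is the second assertion of Proposition \ref{prop-final}.

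\begin{proof}[Proof of Corollary \ref{cor}]
The parity of the Euler characteristic is a bordism invariant. So the fiber class of the projection $\R P^2\times N\to N$ is not toral, and (\ref{cor}.1) follows.

For (\ref{cor}.2), let $K$ be a finite group with non-zero Bogomolov multiplier \cite{Bog}. This means that $H_2(K;\Z)$ is not generated by the classes of maps $T^2\to BK$ (see \cite{Mor}). Let $\Sigma\to BK$ be a closed oriented surface whose class $\alpha$ lies outside the subgroup that they generate. By oriented surgeries on $0$- and $1$-spheres over $BK\times N$, we change $\Sigma\times N$ into a connected manifold $M$ with $\pi_1(M)=K\times\pi_1(N)$. By bordism invariance, the fiber class of $M\to N$ maps to $\alpha$. So it is not toral, and Theorem \ref{thm-vol} applies. Since $H_n(BK\times N;\R)=0$, the simplicial volume of $M$ vanishes by the mapping theorem of \cite{Gr82}.

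For (\ref{cor}.3), it suffices to bound from below the diameter $d$ of a metric on $\R P^2\times T^{n-2}$ with $|\Ric|\le n-1$. By Proposition \ref{prop-final}, $\rho>\sigma$ at some point. If $d\le\sigma/4$, then $\rho>\sigma/2$ everywhere, by (d). The manifold is not aspherical, so it is not an infra-nilmanifold. Theorem \ref{thm-PWY} then gives $d\ge c$.
\end{proof}

\end{document}
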